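\documentclass[a4paper,11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{microtype,amsthm,amssymb,amsmath,enumitem,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\calH}{\mathcal{H}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\tw}{\mathbf{tw}}
\newcommand{\rk}{\mathbf{rk}}
\newcommand{\sSAT}{\mathrm{\#SAT}}
\newcommand{\mSAT}{\mathrm{MaxSAT}}
\newcommand{\SAT}{\mathrm{SAT}}
\newcommand{\sP}{\mathbf{\#P}}
\newcommand{\NP}{\mathbf{NP}}

\title{A dichotomy for model counting on CNF-formulas with forbidden patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A CNF-formula is $\beta$-acyclic exactly if its incidence graph excludes the $6$-cycle as an induced minor, and $\sSAT$ is known to be tractable for such formulas. We determine which other patterns can take the place of the cycle, among all graphs whose edges are subdivided at least three times. If the branch vertices of the pattern can be arranged along a path, then $\sSAT$ can be solved in quasi-polynomial time. Otherwise it is $\sP$-complete. We also classify all classes of formulas that are defined by finitely many forbidden subhypergraphs. One algorithm solves all tractable cases, and it needs no decomposition. The same method gives the corresponding dichotomy for maximum independent set on graphs that exclude a subdivided induced minor.
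\end{abstract}

\section{Introduction}

The problem $\sSAT$ asks for the number of satisfying assignments of a CNF-formula. It is $\sP$-complete, and a long line of work looks for \emph{structural} restrictions, that is, conditions on the hypergraph of the formula, that make it easy. Most such results bound a width measure and apply dynamic programming, see~\cite{STV} and the references there.

Brault-Baron, Capelli and Mengel~\cite{BCM} showed that this is not the whole picture. They gave a polynomial time algorithm for $\beta$-acyclic formulas, extending the decision algorithm of~\cite{OPS}, and proved that these formulas lie outside the framework of~\cite{STV}. Their result has since been generalized through point-width~\cite{CRZ}, nest-set width~\cite{Lanzinger} and $\beta$-hyperorder width~\cite{CI}. All of these are sufficient conditions for tractability. They do not tell us where tractability ends.

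In this article we ask that question for classes that are defined in the same way as $\beta$-acyclicity, by a forbidden pattern. A hypergraph is $\beta$-acyclic if and only if its incidence graph has no induced cycle of length at least six~\cite{ADM}, or equivalently, does not contain the $6$-cycle as an induced minor. Which other graphs can be forbidden instead?

Call the vertices of degree at least three \emph{branch vertices}. We say that a graph is \emph{linear} if its branch vertices can be ordered so that only consecutive ones are joined by a path whose inner vertices have degree two. Cycles, subdivided stars, subdivided caterpillars, subdivisions of $K_{2,k}$ and disjoint unions of these are linear. Subdivisions of $K_4$ and of large binary trees are not.

Our first contribution is algorithmic. For \emph{every} linear graph $P$, we solve $\sSAT$ and $\mSAT$ in quasi-polynomial time on formulas whose incidence graph excludes $P$ as an induced minor (Corollary~\ref{cor:linear}). This covers, for instance, formulas whose $\beta$-cycles have bounded length. The algorithm branches on variables and clauses and splits formulas into components. It does not depend on $P$, and it is given no decomposition or elimination order.

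Our second contribution shows that this is the exact boundary. If $P$ is not linear and its edges are subdivided at least three times, then $\sSAT$ is $\sP$-complete and $\SAT$ is $\NP$-complete (Theorem~\ref{thm:dichotomy}). We also obtain a dichotomy for all classes given by finitely many forbidden subhypergraphs, with no assumption on these hypergraphs (Theorem~\ref{thm:finite}). To our knowledge, neither family of classes had been classified before.

Our results also bear on a well-studied question about graphs. Dallard, Milani\v{c} and \v{S}torgel~\cite{DMS} asked whether maximum weight independent set is tractable whenever a planar graph is excluded as an induced minor. Quasi-polynomial algorithms are known when the excluded graph is a path~\cite{GL,PPR} or a cycle~\cite{GLPPR}, and also when a forest of subdivided claws is excluded as an induced subgraph~\cite{GLMPPR}. Recently Bonnet and Chang~\cite{BC} proved $\NP$-hardness for the $5\times5$ grid, and Czy\.zewska, Masa\v{r}\'ik, Pilipczuk and Rz\k{a}\.zewski~\cite{CMPR} extended this to some trees on 16 vertices. In the appendix we settle the question, up to quasi-polynomial time, for all graphs whose edges are subdivided at least six times. The boundary is again linearity.

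The algorithm is short, and nearly all of the work goes into its runtime analysis. We borrow several ideas. Branching until many almost disjoint separators have been collected is due to Gartland and Lokshtanov~\cite{GL}, and the potential that counts short paths comes from~\cite{PPR,GLPPR}. Induced minors are built from random paths in~\cite{KL}, and degrees are reduced one colour class at a time in~\cite{Korhonen,Bonnet}. The earlier branching algorithms exploit that the excluded graph limits the length of induced paths or cycles. No such limit is available here. The main new step, in Section~\ref{sec:levels}, turns many separators into either a cheap cut or the forbidden pattern.

Our results have two limitations. The running time is $2^{(\log n)^{c}}$, where $c$ depends on the pattern, so on $\beta$-acyclic formulas the algorithm of~\cite{BCM} is faster. Moreover, we do not classify all non-linear patterns that have short edges.

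\section{Preliminaries and notation}

\subsection{Graphs and hypergraphs associated to CNF-formulas}

A set of vertices of a graph $G$ is \emph{connected} if it induces a non-empty connected subgraph. We often identify a path with its vertex set, and a path may have only one vertex. Two sets \emph{touch} if they intersect or are joined by an edge. The \emph{ball of radius $R$} around a set $S$ consists of the vertices at distance at most $R$ from $S$. We write $N(v)$ and $N[v]$ for the open and the closed neighbourhood, and $\tw(G)$ for treewidth.

We assume that no clause contains a variable with both signs. The hypergraph $\calH(F)$ of a CNF-formula $F$ has the variables as vertices and the variable sets of the clauses as edges. The \emph{incidence graph} $I(\calH)$ of a hypergraph joins every edge to its vertices. The graph $I(F)$ joins every clause to its variables. The two graphs $I(F)$ and $I(\calH(F))$ differ only in that several clauses may have the same variable set. As in~\cite{BCM}, a \emph{subhypergraph} is obtained by deleting edges and vertices. Thus subhypergraphs of $\calH$ correspond to induced subgraphs of $I(\calH)$.

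\subsection{Induced minors and chains}

A graph $P$ is an \emph{induced minor} of $G$ if there are disjoint connected \emph{branch sets} $X_u\subseteq V(G)$, $u\in V(P)$, such that distinct sets $X_u$ and $X_v$ touch exactly if $uv\in E(P)$. Multigraphs have no loops. For a multigraph $H$, the graph $H^{(t)}$ is obtained by replacing every edge with a path with $t$ inner vertices. A graph is \emph{$t$-subdivided} if it arises from a multigraph by subdividing every edge at least $t$ times.

\begin{definition}
Let $\Theta_{d,k}$ be the path with $d$ edges in which every edge is replaced by $k$ parallel edges. We call $\Theta_{d,k}^{(t)}$ the \emph{$(d,k,t)$-chain}. A graph is \emph{$(d,k,t)$-chain-free} if it does not contain this graph as an induced minor.
\end{definition}

\begin{lemma}\label{lem:linear}
Every linear graph is an induced minor of some chain.
\end{lemma}
\begin{proof}
Subdividing all edges once, we may assume that no two branch vertices are adjacent. In every component without a branch vertex, declare one vertex to be a branch vertex. Order the branch vertices as $b_1,\ldots,b_p$ according to linearity. The rest of the graph consists of paths, and the ends of each path are attached to at most two branch vertices, which are equal or consecutive.

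Take a chain with large $k$ and $t$ on the vertices $z_1,z_1',\ldots,z_p,z_p'$, and form $b_i$ by contracting one path from $z_i$ to $z_i'$. Many long paths remain from $b_i$ to itself and from $b_i$ to $b_{i+1}$. We obtain each required path from one of them by contracting edges and, if necessary, deleting end vertices. The unused paths are deleted.
\end{proof}

We will find chains in the following form.

\begin{definition}
A \emph{$t$-model} of a multigraph $H$ in $G$ consists of connected sets $Z_v$, $v\in V(H)$, called \emph{hubs}, and sets $W_e$, $e\in E(H)$, called \emph{wires}, such that
\begin{enumerate}[label=(\roman*),nosep]
\item no two hubs touch and no two wires touch,
\item $W_e$ does not touch $Z_v$ unless $v$ is an end of $e$, and
\item for $e=uv$, the distance from $Z_u$ to $Z_v$ in $G[Z_u\cup W_e\cup Z_v]$ is finite and larger than $t$.
\end{enumerate}
\end{definition}

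Replace every wire by the interior of a shortest path as in (iii). Then every wire is an induced path with at least $t$ vertices that avoids the hubs, and it touches its two hubs only at its respective ends. We call such a model \emph{clean}. It follows that, for $t\ge1$, a graph has a $t$-model of $H$ if and only if it has $H^{(t)}$ as an induced minor.

\begin{lemma}\label{lem:twins}
Let $t\geq2$. If $I(\calH(F))$ is $(d,k,t)$-chain-free, then $I(F)$ is $(d,k,t+2)$-chain-free.
\end{lemma}
\begin{proof}
Take a clean $(t+2)$-model of $\Theta_{d,k}$ in $I(F)$ and move both ends of each wire into the adjacent hubs. We get a $t$-model in which all hubs and wires are connected and have at least two vertices. Two such sets that do not touch cannot contain clauses with the same neighbourhood. Hence identifying such clauses preserves (i) and (ii). It also preserves (iii), because paths in the image lift to walks of the same length.
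\end{proof}

\subsection{Known results on treewidth and minors}

We use four published results. The first follows from the polynomial excluded grid theorem, because a grid minor yields a wall as a subgraph.

\begin{theorem}[\cite{CC}]\label{thm:cc}
There is a constant $\alpha\geq1$ such that every graph $G$ has a subgraph $G'$ of maximum degree at most $3$ with $\tw(G)\le(\tw(G')+2)^\alpha$.
\end{theorem}

\begin{theorem}[\cite{Korhonen}]\label{thm:korhonen}
For every $\Delta$ and every planar graph $P$, the graphs of maximum degree at most $\Delta$ that exclude $P$ as an induced minor have bounded treewidth.
\end{theorem}

\begin{theorem}[\cite{ADOV}]\label{thm:adov}
Let $\omega,\Delta\geq1$. The vertices of a graph of treewidth at most $\omega$ and maximum degree at most $\Delta$ can be coloured with two colours so that every monochromatic component has $O(\omega\Delta)$ vertices.
\end{theorem}

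\begin{theorem}[\cite{Mader}]\label{thm:mader}
For every graph $P$ there is a constant $c$ such that every simple graph with $N\geq1$ vertices and at least $cN$ edges has $P$ as a minor.
\end{theorem}

Chains are planar, so Theorem~\ref{thm:korhonen} applies to chain-free graphs.

\section{The algorithm and its correctness}\label{sec:algorithm}

A \emph{signed graph} is a graph with a partition $N(v)=N_0(v)\cup N_1(v)$ for every vertex $v$. No symmetry is required. For $v\in U\subseteq V(G)$ and $b\in\{0,1\}$ we set
\[U^{v,b}:=U\setminus(\{v\}\cup N_b(v)).\]

\begin{definition}
The empty set has \emph{rank} $0$. The rank $\rk(U)$ of a non-empty set $U$ is the least $r$ such that for every connected $C\subseteq U$ there are $v\in C$ and $b\in\{0,1\}$ with $\rk(C^{v,b})\le r-1$. We set $\rk(G):=\rk(V(G))$.
\end{definition}

Clearly, $U'\subseteq U$ implies $\rk(U')\le\rk(U)$.

We sign $I(F)$ as follows. For a variable $x$, the set $N_b(x)$ contains the clauses that are satisfied by $x=b$. For a clause $c$, we put $N_0(c)=\emptyset$ and $N_1(c)=N(c)$. Now give every clause a rational weight $\mu_c$. For $U\subseteq V(I(F))$ define
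\[w(U):=\sum_{a}\ \prod_{\substack{c\in U\\ a\text{ satisfies no literal of }c}}\mu_c,\]
where $a$ ranges over the assignments to the variables in $U$. Let $w(F):=w(V(I(F)))$. If all weights are $0$, this is the number of models of $F$. If $F$ has $n$ variables and all weights are $2^{-n-1}$, then the order of magnitude of $w(F)$ gives the least number of falsified clauses, which solves $\mSAT$.

The search over ranks in the next proof follows Ehrenfeucht and Haussler~\cite{EH}.

\begin{theorem}\label{thm:algorithm}
There is an algorithm that, given a weighted CNF-formula $F$ of encoding size $N$, computes $w(F)$ in time $N^{O(r+1)}$, where $r=\rk(I(F))$.
\end{theorem}
\begin{proof}
We have $w(\emptyset)=1$, and $w(U)$ is the product of its values on the components of $U$. For a variable $x\in U$ we have $w(U)=w(U^{x,0})+w(U^{x,1})$. For a clause $c\in U$ we have
\[w(U)=w(U^{c,0})+(\mu_c-1)\,w(U'),\]
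where $U'$ is obtained from $U^{c,1}$ by deleting the clauses that are satisfied when we falsify the literals of $c$ on the variables in $U$. So for every $v\in U$, the value $w(U)$ is an explicit linear combination of $w(U_0)$ and $w(U_1)$ for sets $U_b\subseteq U^{v,b}$.

The procedure $\mathsf{Count}(U,r)$ either returns $w(U)$ or fails. If $U=\emptyset$, it returns $1$. Otherwise it fails if $r=0$. If $U$ is disconnected, it calls $\mathsf{Count}(C,r)$ for each component $C$. If $U$ is connected, it calls $\mathsf{Count}(U_b,r-1)$ for all choices of $v$ and $b$ until one call succeeds. For this choice it calls $\mathsf{Count}(U_{1-b},r)$ and combines the two values. It fails whenever a value that it needs is not obtained.

Since rank is monotone, an induction on $r$ and $|U|$ shows that the procedure succeeds if $\rk(U)\le r$. One call with budget $r$ leads to at most $N$ calls on connected sets with the same budget, because each of them removes a vertex or fails. Each of these makes at most $2N$ calls with budget $r-1$. All numbers have polynomial bitsize, so the running time is $N^{O(r+1)}$. We try $r=0,1,2,\ldots$ in turn.
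\end{proof}

\section{Runtime analysis of the algorithm}\label{sec:analysis}

In this section we show that chain-free graphs have polylogarithmic rank. We fix $d,k\geq1$ and $t\ge2$, and we say \emph{chain-free} for $(d,k,t)$-chain-free. All implicit constants may depend on $d$, $k$ and $t$. Throughout, $G$ is a chain-free signed graph with $n\geq2$ vertices.

It is convenient to view rank as the length of a game, similar to the splitter game of~\cite{GKS}. The first position is $V(G)$. In every round, an adversary picks a connected subset $C$ of the position, which we call the \emph{current set}. The player answers with $v\in C$ and $b$, and the new position is $C^{v,b}$. The game ends when the position is empty, and $\rk(G)$ is the number of rounds that the player needs to end it. We say that the player can \emph{force} a property in $c$ rounds if she can ensure that, within $c$ rounds, the game ends or a current set has this property. Note that the current sets decrease. The player does not have to be efficient.

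We use the following observation twice. If a vertex $v$ touches a $\gamma$-fraction of a weighted family of sets, then for some $b$ the set $\{v\}\cup N_b(v)$ meets at least a $\gamma/2$-fraction.

\subsection{Some technical lemmas}

The first lemma lets the player spread out any given set of vertices.

\begin{lemma}\label{lem:stretch}
Let $Y\subseteq V(G)$, $y\ge|Y|$, $R\ge1$ and $0<\varepsilon\le1$. In $O(R^2\varepsilon^{-2}\log n)$ rounds the player can force a current set $C$ such that every ball of radius $R$ around a vertex in $G[C]$ contains at most $\varepsilon y$ vertices of $Y$.
\end{lemma}
\begin{proof}
Call a path \emph{short} if it has at most $2R+1$ vertices. Let $p_{uv}$ be the number of short paths from $u$ to $v$ in $G[C]$, and let
\[\Phi:=\sum_{(u,v)\in Y^2}\ln(1+p_{uv}).\]
Then $\Phi=O(y^2R\log n)$, and $\Phi$ never increases. Suppose that some ball contains a set $Y'\subseteq Y$ of more than $\varepsilon y$ vertices. Draw $(u,v)$ uniformly from $Y'\times Y'$, and then draw a short path from $u$ to $v$ in $G[C]$ uniformly. Let $\gamma$ be the largest probability with which a fixed vertex of $C$ touches this path.

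We claim that $\gamma=\Omega(1/R)$. Let $H:=\Theta_{d,k}^{(t+2)}$. Map the vertices of $H$ independently and uniformly to $Y'$, and map each edge to a random short path between the images of its ends. The paths of two disjoint edges are independent, so they touch with probability at most $(2R+1)\gamma$. If $(2R+1)\gamma\,|E(H)|^2<1$, there is an outcome in which no two such paths touch.

Given this outcome, let $Z_v$, for a vertex $v$ of $\Theta_{d,k}$, be the union of the paths of the edges of $H$ at $v$. For an edge $e=uv$ of $\Theta_{d,k}$, let $W_e$ be the union of the paths of its $t+1$ middle edges. Conditions (i) and (ii) hold. Number $Z_u$, these $t+1$ paths and $Z_v$ from $0$ to $t+2$. Consecutive sets intersect, and other pairs do not touch. So the least number of a set containing a vertex changes by at most one along an edge. It is $0$ on $Z_u$ and at least $t+1$ on $Z_v$, which gives (iii). This $t$-model contradicts our assumption on $G$, and the claim follows.

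The player can thus destroy the random path with probability at least $\gamma/2$. If $p_{uv}\ge1$ and an $x$-fraction of these paths is destroyed, then $\ln(1+p_{uv})$ drops by at least $x/2$. Hence $\Phi$ drops by at least $\gamma\varepsilon^2y^2/4$ in this round, and the bound follows.
\end{proof}

The second lemma separates two connected sets, unless they are joined by many wires. A \emph{triple} $(A,Y,B)$ consists of disjoint sets such that $A$ and $B$ are connected and have distance larger than $t$ in $G[A\cup Y\cup B]$. A \emph{link} of the triple is a path in $G[Y]$ of which one end has a neighbour in $A$ and the other has a neighbour in $B$. The triple is \emph{thick} if $G[A\cup Y\cup B]$ contains a $t$-model of $\Theta_{1,k}$ whose hubs contain $A$ and $B$, respectively. Otherwise it is \emph{thin}. The three sets need not lie in the current set.

\begin{lemma}\label{lem:cut}
For every thin triple, the player can force in $O(\log^2n)$ rounds that the current set contains no link of the triple.
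\end{lemma}
\begin{proof}
The player maintains a triple $(A',Y',B')$ inside $A\cup Y\cup B$ with $A\subseteq A'$ and $B\subseteq B'$. The invariant is that every link of $(A,Y,B)$ in the current set contains a link of $(A',Y',B')$. She starts with $(A,Y,B)$. We show how to halve $|Y'|$ in $O(\log n)$ rounds, which suffices.

Consider the links of $(A',Y',B')$ in the current set that have at most $2t+1$ vertices. There are no $k$ of them that pairwise do not touch, since $(A,Y,B)$ is thin. So each of them touches a maximal such family, which has fewer than $k(2t+1)$ vertices. One of these vertices touches a constant fraction of the links. There are $n^{O(1)}$ such links, so the player destroys all of them in $O(\log n)$ rounds.

Let $C$ be the current set after these rounds. If it contains no link of $(A',Y',B')$, we are done. Otherwise let $K$ be the component of $G[A'\cup(Y'\cap C)\cup B']$ that contains $A'$ and $B'$. The distance from $A'$ to $B'$ in $K$ is at least $2t+3$. Delete from $K$ the ball of radius $t$ around $A'$, let $B_1$ be the component containing $B'$, and put $A_1:=V(K)\setminus B_1$. The set $A_1$ is connected, and all its vertices with a neighbour in $B_1$ have distance $t$ from $A'$. Hence both
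\[(A',\,A_1\setminus A',\,B_1)\qquad\text{and}\qquad(A_1,\,B_1\setminus B',\,B')\]
are triples. Every link of $(A',Y',B')$ in $C$ begins with a link of the first and ends with a link of the second. Their middle sets are disjoint subsets of $Y'$, and the player continues with the smaller one.
\end{proof}

The last lemma concerns words. A \emph{$j$-ladder} in a word is a sequence $a_0,\ldots,a_j$ of distinct letters of the word with the following property: after all other letters are deleted, $a_{i-1}$ and $a_i$ occur next to each other, in some order, for every $i$. Let $L:=\lfloor\log_2n\rfloor+2$.

\begin{lemma}\label{lem:word}
Every word of length at most $n$ with at least $L^j$ distinct letters has a $j$-ladder.
\end{lemma}
\begin{proof}
The case $j=0$ is trivial. Suppose that the lemma holds for $j$, let $\lambda:=L^j$, and consider a word of length at most $n$ that has no $(j+1)$-ladder. We show by induction on $i\ge1$ that every factor with at least $i\lambda$ distinct letters has length at least $2^{i-1}$. Since $2^{L-1}>n$, this proves the lemma.

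The case $i=1$ is clear. Write a factor with at least $(i+1)\lambda$ distinct letters as $uu'$, where $u$ has exactly $i\lambda$ distinct letters. If $u'$ has at least $i\lambda$ distinct letters, the length is at least $2^i$, as required.

Otherwise, at least $\lambda$ letters of $u$ do not occur in $u'$, and at least $\lambda$ letters of $u'$ do not occur in $u$. Choose a $j$-ladder from each of these two sets, and delete all other letters. The last remaining letter of $u$ is then next to the first remaining letter of $u'$. So the graph of adjacent letters contains two disjoint paths with $j$ edges each, joined by an edge. This graph has a path with $2\lceil j/2\rceil+1\ge j+1$ edges. Deleting further letters preserves adjacency, so we obtain a $(j+1)$-ladder, a contradiction.
\end{proof}

\subsection{From separators to a bound on the rank}\label{sec:levels}

\begin{definition}
A graph $G$ is \emph{$(m,R)$-separable} if every set $C\subseteq V(G)$ has a subset $S$ of size at most $m$ such that deleting from $G[C]$ the ball of radius $R$ around $S$, taken in $G[C]$, leaves only components with at most $|C|/4$ vertices.
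\end{definition}

In this section we assume that $G$ is $(m,R)$-separable, with $m,R\ge1$, and we show how the player halves a given current set $C_0$. She first collects many separators that are far from each other.

\begin{lemma}\label{lem:cores}
For every $q\geq1$, the player can force in $(qmR\log 2n)^{O(1)}$ rounds a current set $C^*$ for which there are sets $X_1,\ldots,X_q\subseteq C_0$ with the following properties.
\begin{enumerate}[label=\alph*),nosep]
\item Every component of $G[C^*\setminus X_i]$ has at most $|C_0|/4$ vertices.
\item Every $X_i$ is a union of at most $m$ connected sets, which we call \emph{cores}.
\item Any two cores $Z$ and $Z'$, of the same set $X_i$ or of different ones, have distance larger than $t$ in $G[C^*\cup Z\cup Z']$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $q':=qmL$ and $R':=2(R+mt)+t$. The player proceeds in $q'$ phases, and phase $i$ defines a set $B_i$. Let $Y_l$ denote the set of vertices that lie in at least $l$ of the sets $B_i$ defined so far. We maintain $|Y_l|\le n2^{-l}$ for $0\le l\le L$.

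In phase $i$ the player applies Lemma~\ref{lem:stretch} to each $Y_l$ with $l<L$, using $y=n2^{-l}$, $\varepsilon=1/(2q'm)$ and radius $R'$. Let $C_i$ be the resulting current set, and let $S_i\subseteq C_i$ be given by separability. Let $B_i$ be the ball of radius $R'$ around $S_i$ in $G[C_i]$. It contains at most $n2^{-l-1}/q'$ vertices of $Y_l$, and only these can enter $Y_{l+1}$ in this phase. So the invariant holds in all $q'$ phases. In particular $Y_L$ stays empty.

To define $X_i$, start with the ball of radius $R$ around $S_i$ in $G[C_i]$. As long as two of its components have distance at most $t$ in $G[C_i]$, add a shortest path between them. This happens fewer than $m$ times, so $X_i$ stays within distance $R+mt$ of $S_i$ in $G[C_i]$. The cores of $X_i$ are its components.

Let $C^*:=C_{q'}$. Properties a) and b) hold, and so does c) for cores of the same set. If $i<j$ and $S_j\cap B_i=\emptyset$, then $X_i$ and $X_j$ have distance larger than $t$ in $G[C_i]$, and $C_i$ contains $C^*$, $X_i$ and $X_j$. For each $j$, this condition fails for fewer than $mL$ indices $i<j$, because $Y_L$ is empty. Greedy colouring with $mL$ colours therefore gives $q$ indices for which c) holds.
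\end{proof}

Fix $C^*$ and the cores, and let $N\le qm$ be the number of cores. Since $t\geq2$, every vertex of $C^*$ touches at most one core. Let $\lambda:=L^d$. We show next that only few independent paths can touch many cores. It is essential that the bound is linear in $N$. The sampling in the proof is in the style of Clarkson and Shor~\cite{CS}.

\begin{lemma}\label{lem:density}
There is a $\kappa=O(\lambda^{d+1})$, $\kappa\geq1$, independent of $q$, with the following property. If $p$ paths in $G[C^*]$ pairwise do not touch and each of them touches at least $\lambda$ cores, then $p\le\kappa N$.
\end{lemma}
\begin{proof}
Shorten each path so that it touches exactly $\lambda$ cores. Walking along a path and recording the cores that its vertices touch gives a word. By Lemma~\ref{lem:word}, we can fix a $d$-ladder of cores for each path.

Select every core independently with probability $1/\lambda$. Call a path \emph{good} if the selected cores that it touches are exactly those of its ladder. This has probability at least $\lambda^{-d-1}/4$, so we can fix a selection with at least $p\lambda^{-d-1}/4$ good paths. For each of the $d$ consecutive pairs of its ladder, a good path has a subpath that touches these two cores and no other selected core. We say that the path \emph{serves} these pairs. By Lemma~\ref{lem:cores}~c), such a subpath satisfies condition (iii) of a $t$-model.

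Call a pair \emph{popular} if at least $dk$ good paths serve it. Suppose that all $d$ pairs of some good path are popular. Then we can choose $k$ paths for each pair, all $dk$ of them distinct, and we get a $t$-model of $\Theta_{d,k}$. This is impossible, so we can assign to each good path a pair that it serves and that is not popular.

These pairs form a simple graph $\Gamma$ on the selected cores with at least $p\lambda^{-d-1}/(4dk)$ edges. Different edges are served by different paths, so $G$ has a $t$-model of $\Gamma$. Deleting or contracting an edge of $\Gamma$ can be simulated in $\Gamma^{(t)}$ by deleting or contracting its path. Hence $\Theta_{d,k}^{(1)}$ is not a minor of $\Gamma$, as otherwise $G$ would contain the chain. By Theorem~\ref{thm:mader}, $\Gamma$ has $O(N)$ edges.
\end{proof}

We now choose the parameters. Let
\[\ell:=\max(\lambda+1,t),\qquad s:=12(d+1),\qquad\theta_0:=8\kappa m\ell .\]
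Let $h$ be the least integer with $(3/2)^h>\theta_0$, and set $M:=\ell s^h$ and $q:=4M$. As $s$ is constant, $M$ and $q$ are polynomial in $m$ and $L$.

For $u,v\in C^*$, let $D(u,v)$ be the least number of cores touched by a path from $u$ to $v$ in $G[C^*]$. The next lemma is the central step of the analysis.

\begin{lemma}\label{lem:levels}
Let $\rho\in C^*$. In $(mL)^{O(1)}$ rounds the player can force that the current set does not contain both a vertex $u$ with $D(\rho,u)\le M$ and a vertex $v$ with $D(\rho,v)\ge2M$.
\end{lemma}
\begin{proof}
Let $f(v):=D(\rho,v)$ for $v\in C^*$. Then $f$ changes by at most one along an edge, and a path from $u$ to $v$ in $G[C^*]$ touches at least $|f(u)-f(v)|$ cores. A path \emph{crosses} an interval $J$ of integers if its set of $f$-values is exactly $J$. Every path whose values include $J$ has a subpath that crosses $J$. A \emph{$J$-piece} is a component of $G[f^{-1}(J)]$ that contains a path crossing $J$. By Lemma~\ref{lem:density}, there are at most $\kappa N$ such pieces when $|J|>\lambda$. Let $J_0:=\{M,\ldots,2M-1\}$.

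\medskip\noindent\emph{The strategy.}
Consider two subintervals $J<J'$ of $J_0$, each with more than $\lambda$ elements, that have at least $t$ integers between them. For a $J$-piece $K$, a $J'$-piece $K'$ and integers $x\in J$, $x'\in J'$, we get a triple
\begin{equation}\label{eq:triple}
\bigl(K,\ \{v\in C^*\mid x<f(v)<x'\}\setminus(K\cup K'),\ K'\bigr).
\end{equation}
There are at most $M^6(\kappa N)^2$ such triples. The player applies Lemma~\ref{lem:cut} to all that are thin. Suppose that the current set afterwards still contains vertices $u$ and $v$ as in the statement. It is connected, so it contains a path $Q$ that crosses $J_0$. We will construct a chain from $Q$.

\medskip\noindent\emph{Choosing a scale.}
Call $J_0$ the \emph{block} of depth $0$. A block of depth $j<h$ is cut into $s$ intervals of equal length, its \emph{children}, which are blocks of depth $j+1$. Blocks of depth $h$ have $\ell$ elements, and we call their pieces \emph{atoms}. Applying Lemma~\ref{lem:density} separately to the blocks of depth $h$ in even and in odd positions shows that there are at most $2\kappa N\le\theta_0s^h$ atoms.

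For a piece $K$ of a block of depth $j$, let $\theta(K)$ be the number of atoms in $K$ divided by $s^{h-j}$. We have $\theta(K)\ge1$, because $K$ contains an atom for each block of depth $h$ inside its own block.

Choose a block $J$, of depth $j$, and a $J$-piece $K$ such that $K$ contains a subpath $Q'$ of $Q$ crossing $J$ and $\theta(K)\le(2/3)^j\theta_0$. Such a choice exists for $j=0$, and we take $j$ as large as possible. By the definition of $h$ we have $j<h$.

The \emph{load} of a child of $J$ is the sum of $\theta(K')$ over its pieces $K'\subseteq K$. The loads add up to at most $s\,\theta(K)$. So at least $s/4=3(d+1)$ children have load at most $\frac43\theta(K)$, and we call these \emph{light}. Consider a piece $K'$ of a child that contains a subpath of $Q'$ crossing this child. Then $K'\subseteq K$, and $\theta(K')>\frac23\theta(K)$ by the maximality of $j$. Consequently:
\begin{equation}\label{eq:unique}
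\text{all subpaths of $Q'$ that cross a given light child lie in the same piece of that child.}
\end{equation}

\medskip\noindent\emph{Building the chain.}
Take $3(d+1)$ light children in increasing order and discard every third one. Call the others $J_0^-<J_0^+<J_1^-<\dots<J_d^-<J_d^+$. Let $\hat J_i$ be the smallest interval containing $J_i^-$ and $J_i^+$. At least $t$ integers lie between any two of these intervals. Let $K_i$ be a $\hat J_i$-piece that contains a subpath of $Q'$ crossing $\hat J_i$. This subpath contains crossings of $J_i^-$ and of $J_i^+$. So by~\eqref{eq:unique}, \emph{every} subpath of $Q'$ that crosses $J_i^-$ or $J_i^+$ lies in $K_i$.

For $1\le i\le d$ define
\[Y_i:=\{v\in C^*\mid\min J_{i-1}^+<f(v)<\max J_i^-\}\setminus(K_{i-1}\cup K_i).\]
Take a minimal subpath of $Q'$ from $K_{i-1}$ to $K_i$. Its interior avoids both pieces, so no part of the interior crosses $J_{i-1}^+$ or $J_i^-$. The interior has a vertex whose value lies between $\hat J_{i-1}$ and $\hat J_i$, and thus it is contained in $Y_i$. It is therefore a link of $(K_{i-1},Y_i,K_i)$ that lies in the current set. This triple has the form~\eqref{eq:triple}, so it must be thick.

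Choose a clean $t$-model of $\Theta_{1,k}$ in $G[K_{i-1}\cup Y_i\cup K_i]$ with hubs $A_i\supseteq K_{i-1}$ and $B_i\supseteq K_i$. Its wires lie in $Y_i$, and so do $A_i\setminus K_{i-1}$ and $B_i\setminus K_i$. Comparing values of $f$, we see that no two sets $Y_i$ touch, that no two sets $K_i$ touch, and that $Y_i$ touches no $K_{i'}$ with $i'\notin\{i-1,i\}$. Hence the hubs $A_1,\ B_1\cup A_2,\ \ldots,\ B_{d-1}\cup A_d,\ B_d$ together with all wires form a $t$-model of $\Theta_{d,k}$. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:separable}
If $G$ is chain-free and $(m,R)$-separable, then $\rk(G)\le(mRL)^{O(1)}$.
\end{theorem}
\begin{proof}
It suffices to force, in $(mRL)^{O(1)}$ rounds, a current set of size at most $|C_0|/2$. The player first applies Lemma~\ref{lem:cores} with $q=4M$. As long as the current set has more than $|C_0|/2$ vertices, she picks a \emph{root} $\rho$ in it and applies Lemma~\ref{lem:levels}.

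Let $C\subseteq C^*$ have more than $|C_0|/2$ vertices, and let $\rho\in C^*$. For each $i$, at most $|C_0|/4<|C|/2$ vertices can be reached from $\rho$ in $G[C^*]$ without meeting $X_i$. By averaging, some $v\in C$ has $D(\rho,v)\ge q/2=2M$.

This has two consequences. First, every root is the start of a path in $G[C^*]$ that touches exactly $\lambda$ cores. Second, by Lemma~\ref{lem:levels}, every later root $\rho'$ satisfies $D(\rho,\rho')>M\geq2\lambda$. So the paths of different roots do not touch. By Lemma~\ref{lem:density}, there are at most $\kappa N$ roots.
\end{proof}

\subsection{Proof of the runtime bound}

It remains to show that chain-free graphs are separable with polylogarithmic parameters. We first obtain a weaker bound and then use Theorem~\ref{thm:separable} to improve it. The starting point is the clustering of Miller, Peng and Xu~\cite{MPX}, with the analysis of~\cite{MPVX}. For $0<\beta\le1/4$ let
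\[R_\beta:=\frac{3\ln n}{\beta},\qquad\tau_\beta:=\Bigl\lceil\frac{2\ln n}{\ln(1/(2\beta))}\Bigr\rceil.\]

\begin{lemma}\label{lem:mpx}
The vertices of a graph with at most $n$ vertices can be partitioned into clusters, each with a centre, such that every closed neighbourhood meets at most $\tau_\beta$ clusters. Moreover, every shortest path from a centre to a vertex of its cluster stays in the cluster and has length at most $R_\beta$.
\end{lemma}
\begin{proof}
Draw independent exponential variables $\delta_c$ of rate $\beta$, one for each vertex $c$. Assign $v$ to the centre $c$ that maximizes $\delta_c-\mathrm{dist}(c,v)$. Then all vertices on a shortest path from $c$ to $v$ are assigned to $c$ as well. The length of this path is at most $\max_c\delta_c$, which exceeds $R_\beta$ with probability at most $n^{-2}$.

If $N[v]$ meets the cluster of $c$, then $\delta_c-\mathrm{dist}(c,v)$ is within $2$ of the maximum. Condition on the $(\tau_\beta+1)$-st largest of these values and on the centres that exceed it. By memorylessness, all of them exceed it by at most $2$ with probability at most $(1-e^{-2\beta})^{\tau_\beta}\le n^{-2}$. A union bound over $v$ completes the proof.
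\end{proof}

For a family $\calC$ of disjoint connected sets, let $G/\calC$ be the graph obtained by contracting each of them.

\begin{lemma}\label{lem:thin}
Suppose that every set in $\calC$ has a designated centre. Then $G$ has an induced subgraph $G'$ with $\tw(G/\calC)\le(\tw(G')+2)^\alpha$ that meets each $C\in\calC$ in a union of at most three shortest paths of $G[C]$ starting at the centre.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:cc} to $G/\calC$, and represent each edge of the resulting subgraph by an edge of $G$. Keep the ends of these edges, and join those in a set $C\in\calC$ to its centre by shortest paths of $G[C]$. The subgraph of $G/\calC$, without its isolated vertices, is a minor of the graph induced by the kept vertices.
\end{proof}

\begin{lemma}\label{lem:separators}
If every induced subgraph of $G$ with maximum degree at most $9\tau_\beta$ has treewidth at most $\omega$, then $G$ is $(m,R_\beta)$-separable with $m=O((\omega+2)^\alpha)$.
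\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:mpx} to $G[C]$ and Lemma~\ref{lem:thin} to the resulting clusters $\calC$. The paths that we obtain are shortest paths of $G[C]$, so a vertex of $C$ has at most three neighbours on each of them. Hence the subgraph has maximum degree at most $9\tau_\beta$, and $\tw(G[C]/\calC)\le(\omega+2)^\alpha$. Weight each cluster by its size. Deleting at most four suitable bags of a tree decomposition leaves only components of weight at most $|C|/4$. Let $S$ consist of the centres of the clusters in these bags.
\end{proof}

\begin{corollary}\label{cor:weak}
For every fixed $\eta>0$, chain-free graphs with $n$ vertices and maximum degree at most $\Delta$, where $\Delta\geq1$, have treewidth $O(\Delta n^\eta)$.
\end{corollary}
\begin{proof}
Let $\beta:=n^{-\varepsilon}/4$ for a small constant $\varepsilon>0$. Then $\tau_\beta\le\lceil2/\varepsilon\rceil$. By Theorem~\ref{thm:korhonen} and Lemma~\ref{lem:separators}, the graph is $(O(1),O(n^\varepsilon\log n))$-separable. The exponent in Theorem~\ref{thm:separable} does not depend on $\varepsilon$, so for small enough $\varepsilon$ the rank is $O(n^\eta)$, for any signing. A move of the player deletes at most $\Delta+1$ vertices. By induction, the treewidth is therefore at most $\Delta+1$ times the rank.
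\end{proof}

We now remove the dependence on $n$.

\begin{lemma}\label{lem:degree}
Chain-free graphs of maximum degree at most $\Delta$, where $\Delta\ge2$, have treewidth $\Delta^{O(1)}$.
\end{lemma}
\begin{proof}
Let $\omega:=\tw(G)\geq1$ and $\eta:=1/(8\alpha^3)$. Let $G^3$ be the graph that joins vertices at distance at most three in $G$. Its maximum degree is at most $\Delta^4$. For every set $K$ we have
\[\tw(G^3[K])=O\bigl(\Delta^4(\tw(G[N[K]])+1)\bigr),\]
as one sees by replacing every vertex in a bag with its ball of radius three in $G[N[K]]$.

By Theorem~\ref{thm:adov}, we can colour $G^3$ with two colours so that every monochromatic component $K$ has $O(\omega\Delta^8)$ vertices. Corollary~\ref{cor:weak} gives $\tw(G[N[K]])=O(\omega^\eta\Delta^{10})$. Applying Theorem~\ref{thm:adov} again to each $G^3[K]$, we get a partition $V_1,\ldots,V_4$ of $V(G)$ such that the components of each $G^3[V_i]$ have $O(\omega^\eta\Delta^{18})$ vertices. Hence the components of each $G[N[V_i]]$ have at most $z=O(\omega^\eta\Delta^{19})$ vertices.

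Let $G_0:=G$. For $i=1,\ldots,4$, let $\calC_i$ consist of the components of the subgraph of $G_{i-1}$ induced by its vertices in $N_G[V_i]$. Let $G_i$ be obtained from $G_{i-1}$ and $\calC_i$ by Lemma~\ref{lem:thin}, with arbitrary centres. A vertex of $V_i$ in $G_{i-1}$ lies in the same set of $\calC_i$ as all its neighbours in $G_{i-1}$. So if it remains in $G_i$, its degree there is at most $9$. Thus $G_4$ has maximum degree at most $9$, and $\tw(G_4)=O(1)$ by Theorem~\ref{thm:korhonen}. Moreover,
\[\tw(G_{i-1})+2\le z\bigl(\tw(G_{i-1}/\calC_i)+1\bigr)+1\le3z\,(\tw(G_i)+2)^\alpha .\]
It follows that $\omega=O(z^{4\alpha^3})=O(\omega^{1/2}\Delta^{76\alpha^3})$, and so $\omega=\Delta^{O(1)}$.
\end{proof}

We can now prove the main theorem of this section.

\begin{theorem}\label{thm:rank}
For all $d$, $k$ and $t$ there is a constant $c$ such that every $(d,k,t)$-chain-free signed graph with $n\geq2$ vertices has rank $O((\log n)^c)$.
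\end{theorem}
\begin{proof}
Increasing $t$ only enlarges the class, so we may assume $t\geq2$. For $\beta=1/4$, both $\tau_\beta$ and $R_\beta$ are $O(\log n)$. By Lemmas~\ref{lem:degree} and~\ref{lem:separators}, the graph is $(L^{O(1)},O(\log n))$-separable. Now apply Theorem~\ref{thm:separable}.
\end{proof}

Together with Lemmas~\ref{lem:linear} and~\ref{lem:twins} and Theorem~\ref{thm:algorithm}, this gives our tractability result.

\begin{corollary}\label{cor:linear}
Let $P$ be a linear graph. Then $\sSAT$ and $\mSAT$ can be solved in quasi-polynomial time on the formulas $F$ for which $I(\calH(F))$ excludes $P$ as an induced minor.
\end{corollary}

\section{The limits of tractability}

In this section we complement the algorithm with hardness results. This yields the two dichotomies.

\subsection{Forbidden induced minors}

The incidence graphs in the following reduction are a variant of the graphs of Pohoata~\cite{Pohoata} and Davies~\cite{Davies}.

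\begin{theorem}\label{thm:dichotomy}
Let $\calP$ be a set of $3$-subdivided graphs. Consider the formulas $F$ such that $I(\calH(F))$ has no induced minor in $\calP$. If $\calP$ contains a linear graph, then $\sSAT$ can be solved on these formulas in quasi-polynomial time. Otherwise, $\sSAT$ is $\sP$-complete and $\SAT$ is $\NP$-complete on them.
\end{theorem}
\begin{proof}
The first case is Corollary~\ref{cor:linear}. For the second, let $\varphi$ be any CNF-formula with variables $x_1,\ldots,x_n$ and clauses $c_1,\ldots,c_m$. Introduce variables $y_{i,j}$ for $1\le i\le m$ and $0\le j\le n$. The formula $F$ has the unit clauses $\neg y_{i,0}$ and $y_{i,n}$, and for $j\ge1$ it expresses that
\[y_{i,j}\leftrightarrow\bigl(y_{i,j-1}\vee\text{``the value of $x_j$ satisfies $c_i$''}\bigr).\]
We write this constraint with clauses that each contain all three variables of $e_{i,j}:=\{y_{i,j-1},y_{i,j},x_j\}$, also when $x_j$ does not occur in $c_i$. Then $F$ and $\varphi$ have the same number of models.

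Let $G:=I(\calH(F))$. Deleting all $x_j$ from $G$ leaves a disjoint union of paths. Moreover, $N[x_j]$ separates $x_{j'}$ from $x_{j''}$ whenever $j'<j<j''$.

Suppose that a $3$-subdivided graph $P$ is an induced minor of $G$. We show that $P$ is linear. Let $u$ be a branch vertex. A disjoint union of paths has no induced minor with a vertex of degree three. So there is a vertex $u'\in N_P[u]$ whose branch set contains some $x_{j(u)}$. Branch vertices have distance at least four from each other, so the numbers $j(u)$ are distinct. We order the branch vertices by them.

Assume that $j(u)<j(v)<j(w)$ and that $u$ and $w$ are joined by a path whose inner vertices have degree two. Let $T$ consist of this path, $u'$ and $w'$. The branch sets of $T$ form a connected set that contains $x_{j(u)}$ and $x_{j(w)}$, so this set meets $N[x_{j(v)}]$. Hence $v'$ touches $T$, and $v$ has distance at most two from $T$. But every vertex of $T$ has distance at least three from $v$. This contradiction shows that $P$ is linear.
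\end{proof}

\subsection{Forbidden subhypergraphs}

A \emph{tripod forest} is a forest of maximum degree at most three in which every component has at most one branch vertex. A hypergraph is of \emph{vertex type} if its incidence graph is a tripod forest all of whose branch vertices are vertices of the hypergraph. It is of \emph{edge type} if its incidence graph is a tripod forest all of whose branch vertices are edges of the hypergraph. If there is no branch vertex, it is of both types.

\begin{theorem}\label{thm:finite}
Let $\calF$ be a finite set of hypergraphs. Consider the formulas $F$ such that $\calH(F)$ has no subhypergraph isomorphic to a member of $\calF$. If $\calF$ has a member of vertex type and a member of edge type, then $\sSAT$ can be solved on these formulas in quasi-polynomial time. Otherwise it is $\sP$-complete on them.
\end{theorem}
\begin{proof}
Let $p\geq1$ bound the number of nodes in the incidence graphs of the members of $\calF$.

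For the first case, we show that $I(\calH(F))$ is $(4p,3,p+2)$-chain-free, so that Corollary~\ref{cor:linear} applies. Suppose that it has a clean $(p+2)$-model of $\Theta_{4p,3}$. Consider a hub $Z$ and the three wires $W_1,W_2,W_3$ that lead to the next hub. Let $Q$ be a shortest path in $W_1\cup Z\cup W_2$ between the far ends of $W_1$ and $W_2$. Take a shortest path in $W_3\cup Z$ from the far end of $W_3$ to a node $u$ that has a neighbour on $Q$.

If $u$ has only one neighbour on $Q$, the two paths induce a subdivided claw. Otherwise, the first and the last neighbour of $u$ on $Q$ are not adjacent, because the graph is bipartite. Deleting the part of $Q$ between them then leaves a subdivided claw with centre $u$. In both cases, all three legs have at least $p+1$ nodes.

Using every second hub, we get $2p$ such claws that pairwise do not touch. At least $p$ of them have their centres on the same side of the incidence graph. These contain the incidence graph of a member of $\calF$ as an induced subgraph, with the sides respected. This is a contradiction.

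Now assume that $\calF$ has no member of vertex type. We reduce from counting the models of a 2-CNF-formula, which is $\sP$-complete~\cite{Valiant}. Give every occurrence of a variable its own copy. Connect the copies of each variable by a tree of maximum degree three, whose branchings are new variables and whose edges are sequences of more than $p$ binary equality constraints. This preserves the number of models. In the resulting incidence graph, all nodes of degree three are variables. They have distance more than $p$ from each other, and all cycles have length more than $p$. So every subhypergraph whose incidence graph has at most $p$ nodes is of vertex type, and no member of $\calF$ occurs.

If $\calF$ has no member of edge type, we start from a 3-CNF-formula and realize the branchings by ternary equality constraints. Then all nodes of degree three are edges, and the same argument applies.
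\end{proof}

\section{Conclusion}

We have classified $\sSAT$, up to quasi-polynomial time, on all classes defined by excluding $3$-subdivided induced minors from the incidence graph, and on all classes defined by finitely many forbidden subhypergraphs. From this point of view, the cycle that defines $\beta$-acyclicity is one of the simplest members of a large family of patterns. Excluding any member of this family makes model counting tractable, and among subdivided patterns there are no others, unless $\NP$ has quasi-polynomial algorithms.

The most immediate open question is whether the tractable cases are in polynomial time. This would be interesting already for formulas whose $\beta$-cycles have bounded length. It could not follow from a better bound on the rank alone, since even paths have logarithmic rank. A combination with the elimination technique of~\cite{BCM} might help.

A second question concerns patterns with short edges. Non-linear patterns can be tractable when their branch vertices are close to each other, and the general boundary is unknown.

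Finally, Theorem~\ref{thm:algorithm} applies to every class of polylogarithmic rank, whether or not it excludes a chain. It would be interesting to know whether some class of hypergraphs that is closed under taking subhypergraphs has tractable $\sSAT$ although its formulas have larger rank.

\appendix
\section{Extension to independent sets}

Theorem~\ref{thm:rank} holds for all signed graphs, not only for bipartite ones. It therefore also applies to independent sets. For the hardness part below, recall that the first hard planar patterns were found in~\cite{BC,CMPR}. We give a direct construction that covers all non-linear $6$-subdivided patterns.

\begin{theorem}
Let $P$ be a graph. If $P$ is linear, then on graphs that exclude $P$ as an induced minor one can find a maximum weight independent set, and count the independent sets, in quasi-polynomial time. If $P$ is $6$-subdivided and not linear, then maximum independent set is $\NP$-hard on these graphs.
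\end{theorem}
\begin{proof}
Sign the graph by $N_0(v)=\emptyset$ and $N_1(v)=N(v)$. The independent sets in $U$ that avoid $v$ are those in $U^{v,0}$. The ones that contain $v$ correspond to those in $U^{v,1}$. Both problems decompose over components. So the procedure of Theorem~\ref{thm:algorithm} applies, and the first claim follows from Lemma~\ref{lem:linear} and Theorem~\ref{thm:rank}.

For the second claim, take a CNF-formula with variables $x_1,\ldots,x_n$ and clauses $c_1,\ldots,c_m$. For all $i$ and $j$, create a clique $K_{i,j}$ whose vertices are the pairs $(b,a)\in\{0,1\}^2$. The \emph{output} of such a vertex is $1$ if $a=1$ or $x_j=b$ satisfies $c_i$, and it is $0$ otherwise. In $K_{i,1}$ keep only the vertices with $a=0$, and in $K_{i,n}$ keep only those with output $1$. Join a vertex of $K_{i,j}$ to $(b,a)\in K_{i,j+1}$ if its output differs from $a$. Call $\bigcup_iK_{i,j}$ the $j$-th \emph{slice}, and join any two vertices of the same slice that have different values $b$. This graph has an independent set of size $mn$ if and only if the formula is satisfiable.

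Suppose that a $6$-subdivided graph $P$ is an induced minor of this graph, with branch sets $X_u$. We show that $P$ is linear. Call a slice \emph{mixed} if the branch sets contain vertices of this slice with both values of $b$.

Let $u$ be a branch vertex, and let $u\,v_l\,w_l$, for $l=1,2,3$, be the beginnings of three paths leaving $u$. We claim that the branch set of one of these seven vertices meets a mixed slice. Otherwise, all seven sets lie in a single row $\bigcup_jK_{i,j}$. The sets $X_u,X_{w_1},X_{w_2},X_{w_3}$ pairwise do not touch, so they meet disjoint intervals of the cliques of this row. Two of the sets $X_{w_l}$ lie on the same side of $X_u$, say with $X_{w_1}$ between $X_u$ and $X_{w_2}$. Then the connected set $X_u\cup X_{v_2}\cup X_{w_2}$ touches $X_{w_1}$, which is impossible.

So there is a vertex $u'$ within distance two of $u$ whose branch set contains a vertex $z$ of a mixed slice $j(u)$. Some branch set contains a vertex $z'$ of this slice with the other value of $b$. The vertices $z$ and $z'$ are adjacent and together dominate the slice. Hence every branch set that meets this slice belongs to a vertex within distance four of $u$. Branch vertices have distance at least seven from each other, so the numbers $j(u)$ are distinct.

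Assume that $j(u)<j(v)<j(w)$ and that $u$ and $w$ are joined by a path whose inner vertices have degree two. Extend this path by shortest paths to $u'$ and $w'$, and call the resulting set $T$. The branch sets of $T$ form a connected set, which must meet slice $j(v)$. So $T$ has a vertex within distance four of $v$. But all vertices of $T$ have distance at least five from $v$. Hence ordering the branch vertices by $j(u)$ shows that $P$ is linear.
\end{proof}

\end{document}
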